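# Completeness of the Bethe ansatz for the Hubbard chain

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Lieb–Wu Bethe ansatz is complete for the homogeneous Hubbard chain of any length, at every real coupling $U\neq0$, with periodic or twisted boundary conditions. We write the Lieb–Wu equations as a polynomial system. Every solution is simple and gives a nonzero Bethe vector, and these vectors form an orthogonal basis of the highest-weight space. Neither the string hypothesis nor a genericity assumption is used. For complex coupling and twists, the Hamiltonian is conjugate to multiplication by the energy on the coordinate ring of the system. We also prove the norm formula conjectured by Göhmann and Korepin in 1999.

## 1. Introduction and results

### 1.1 The problem

For $U,z_\uparrow,z_\downarrow\in\mathbb C^\times$ let
$$H=-\sum_{n=0}^{L-1}\sum_{\alpha=\uparrow,\downarrow}\mathsf c^\dagger_{n\alpha}(\mathsf c_{n+1,\alpha}+\mathsf c_{n-1,\alpha})+U\sum_{n=0}^{L-1}\mathsf n_{n\uparrow}\mathsf n_{n\downarrow},\qquad \mathsf c_{n+L,\alpha}=z_\alpha\mathsf c_{n\alpha}.$$
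Let $\mathcal H_{N,M}$ be the sector with $N$ electrons, $M$ of them with spin down. By spin reversal and the particle–hole map, which change the twists, it suffices to treat $0\le 2M\le N\le L$. We assume this throughout.

Put $x_j=e^{ik_j}$, $u(x)=(x^{-1}-x)/U$ and $u_j=u(x_j)$. Write the usual spin rapidities as $\Lambda_l=iU\lambda_l/2$. The Lieb–Wu equations [1] are
$$\begin{aligned}
\mathfrak a_j&:=\frac{x_j^L}{z_\uparrow}\prod_{l=1}^M\frac{u_j-\lambda_l-\frac12}{u_j-\lambda_l+\frac12}=1,\\
\mathfrak b_l&:=\frac{z_\uparrow}{z_\downarrow}\prod_{j=1}^N\frac{\lambda_l-u_j-\frac12}{\lambda_l-u_j+\frac12}\prod_{m\ne l}\frac{\lambda_l-\lambda_m+1}{\lambda_l-\lambda_m-1}=1,
\end{aligned}\tag{1}$$
and the energy is $E=-\sum_j(x_j+x_j^{-1})$. Call a solution *regular* if the $x_j$ are distinct, the $\lambda_l$ are distinct, and no numerator or denominator in (1) vanishes. The completeness problem asks whether the Bethe vectors, together with their descendants under the symmetries of $H$, give all eigenstates.

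### 1.2 Previous results

- Essler, Korepin and Schoutens [2] proved that regular Bethe vectors are extremal-weight vectors for $SO(4)$. They obtained the count $4^L$ assuming Takahashi's string hypothesis [3]. Rigorous counts of solutions exist for one down spin [4, 5].
- Goldbaum [6] constructed the ground-state solution at half filling and announced that its wave function is nonzero for all but finitely many $U$.
- Göhmann and Korepin [7] conjectured a determinant formula for the norm. They checked it for $M=0$, for $M=1$ with $N\le3$, and in limiting regimes.
- Maillet, Niccoli and Vignoli [8] constructed a separation-of-variables basis for the *inhomogeneous* chain with generic parameters. They left the characterization of the spectrum open and recorded the norm formula as unproved.
- Ishiyama, Fujimoto and Sasamoto [9] proved an integral formula for the propagator on the *infinite* lattice.

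For Yangian spin chains, completeness is due to Mukhin, Tarasov and Varchenko [10] and, for $\mathfrak{gl}_{m|n}$, to Chernyak, Leurent and Volin [11]. These results do not cover the Hubbard chain. To my knowledge, completeness on the finite ring and the norm conjecture have both remained open.

### 1.3 The polynomial system and its Bethe vectors

Set $\sigma=1$ if $z_\uparrow=z_\downarrow$, and $\sigma=0$ otherwise. Set $\tau=1$ if $z_\uparrow z_\downarrow=(-1)^L$, and $\tau=0$ otherwise.

If $\sigma=1$, then $H$ commutes with the spin operators $S^\pm$. The operators $\eta=\sum_n(-1)^n\mathsf c_{n\uparrow}\mathsf c_{n\downarrow}$ and $\eta^\dagger$ generate a second $\mathfrak{sl}_2$ commuting with spin. If $\tau=1$, they shift the energy by $\mp U$. It therefore suffices to diagonalize $H$ on the *highest-weight space*
$$\mathcal H^\circ=\{\psi\in\mathcal H_{N,M}:\ S^+\psi=0\text{ if }\sigma=1,\ \ \eta\psi=0\text{ if }\tau=1\}.$$

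Write $g^\pm(u)=g(u\pm\frac12)$. The unknowns are three polynomials:

- $F(x)=\prod_{j=1}^N(x-x_j)$, with $F(0)\ne0$;
- $a(u)=\prod_{l=1}^M(u-\lambda_l)$;
- $c(u)$ of degree $N-M+\sigma$, with no $u^M$ term if $\sigma=1$.

The *polynomial Lieb–Wu system* is
$$z_\downarrow a^-c^+-z_\uparrow a^+c^-=W(u):=\prod_{j=1}^N(u-u_j),\tag{2}$$
$$x^La^-(u(x))\equiv z_\uparrow a^+(u(x)),\qquad x^Lc^-(u(x))\equiv z_\downarrow c^+(u(x))\pmod{F(x)}.\tag{3}$$
The congruences are in $\mathbb C[x^{\pm1}]$. These are equations on the coefficients of $a,c,F$. Let $\mathcal S$ be the scheme they define and $\mathcal A$ its coordinate ring. Every regular solution of (1) gives a point of $\mathcal S$ (Lemma 2).

Let $V=\mathbb C^2$, and let $P_{ij}$ exchange two tensor factors. Define
$$T(\lambda)=(\lambda-u_N-\tfrac12+P_{0N})\cdots(\lambda-u_1-\tfrac12+P_{01}).$$
With $B=T_{\uparrow\downarrow}$ and $C=T_{\downarrow\uparrow}$, put
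$$v(\mathbf u)=\prod_lB(\lambda_l)\,|{\uparrow\cdots\uparrow}\rangle,\qquad v^*(\mathbf u)=\langle{\uparrow\cdots\uparrow}|\prod_lC(\lambda_l).$$
Let $\rho=\prod_{l\neq m}(\lambda_l-\lambda_m+1)$ and $\Delta(\mathbf x)=\prod_{j<k}(x_j-x_k)$. For $n\in\mathbb Z^N$ set
$$\Phi(n)=\frac1{\rho\,\Delta(\mathbf x)}\sum_{w\in S_N}\operatorname{sgn}(w)\,x_{w1}^{n_1}\cdots x_{wN}^{n_N}\;v(u_{w1},\dots,u_{wN}).\tag{4}$$
Up to the prefactor, this is the usual Bethe wave function [12]. We show in §3 that it extends to a regular function of $s=(a,c,F)$ on the variety (2).

We identify states with functions $\{0,\dots,L-1\}^N\to V^{\otimes N}$ that are antisymmetric under simultaneous permutations of coordinates and tensor factors. The *Bethe vector* $\Psi(s)$ is the state that equals $\Phi(n)$ for $n_1\le\dots\le n_N$.

### 1.4 Results

**Theorem A.** Let $U,z_\uparrow,z_\downarrow\in\mathbb C^\times$ be arbitrary. Then $\mathcal S$ is finite, and
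$$\dim\mathcal A=\dim\mathcal H^\circ=D:=\frac{L!\,(L+\sigma+\tau)!\,(N-2M+1)^\sigma(L-N+1)^\tau}{M!\,(N-M+\sigma)!\,(L-N+M+\tau)!\,(L-M+\sigma+\tau)!}.$$
There is a linear isomorphism $\mathcal A\to\mathcal H^\circ$ that carries multiplication by $E$ to $H$. The vectors $\Psi(s)$, $s\in\mathcal S$, are linearly independent eigenvectors in $\mathcal H^\circ$ with eigenvalues $E(s)$.

**Theorem B (completeness).** Let $U\ne0$ be real and $|z_\uparrow|=|z_\downarrow|=1$. Then (2)–(3) has exactly $D$ solutions, all simple, and their Bethe vectors form an orthogonal basis of $\mathcal H^\circ$. Every solution is invariant under $x_j\mapsto1/\bar x_j$, $\lambda_l\mapsto-\bar\lambda_l$.

In particular, for the periodic chain of even length, the Bethe vectors and their $SO(4)$ descendants form an eigenbasis of the whole $4^L$-dimensional Fock space.

**Theorem C (norm formula).** Under the hypotheses of Theorem B, take a regular solution of (1) and put $\psi=\rho\,\Delta(\mathbf x)\,\Psi/\prod_lW(\lambda_l+\frac12)$. Let $M'$ be the number of pairs $\{x_j,1/\bar x_j\}$ off the unit circle. Then
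$$\sum_{n\in\{0,\dots,L-1\}^N}|\psi(n)|^2=(-1)^{M+M'}N!\prod_{l<m}\Big(1-\frac1{(\lambda_l-\lambda_m)^2}\Big)\det\frac{\partial(\log\mathfrak a,\log\mathfrak b)}{\partial(\log\mathbf x,\boldsymbol\lambda)}.$$

For $z_\uparrow=z_\downarrow=1$ this is the conjecture of [7], including its sign. Indeed, $\psi$ is the wave function used there. The action in [7] has derivatives $-i\log\mathfrak a_j$ and $-i\log\mathfrak b_l$, up to constants, with respect to $\sin k_j$ and $\Lambda_l$. Hence its Hessian determinant times $(U/2)^M\prod_j\cos k_j$ is $(-1)^M$ times our determinant.

**Corollary D.** Fix $U\in\mathbb C^\times$. For $(z_\uparrow,z_\downarrow)$ outside a proper algebraic subset, the regular solutions of (1) give a basis of $\mathcal H_{N,M}$.

The polynomial form is needed for a statement valid at all parameters. For example, take $z_\uparrow=z_\downarrow=1$, $N=2$, $M=1$, $e^{ikL}=-1$ and $U=-8\cos k/L\ne0$. Then $F=(x-e^{ik})^2$ and $a=u-u(e^{ik})$ give a point of $\mathcal S$. By Theorem B, the regular solutions miss a state at this coupling.

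**Method and credit.** We replace $x^L$ by a generic nearby polynomial and prove orthogonality and a norm formula for the perturbed equations. In the limit, the scalar product becomes the Grothendieck residue pairing on $\mathcal A$, which is nondegenerate. A Bézout count then finishes the proof.

Deducing completeness from a norm formula follows Tarasov and Varchenko [13]. Treating $x^L$ as a free function follows Korepin [14]. The second polynomial $c$ and the scheme-theoretic viewpoint come from [15, 10]. Formula (14) is a form of Brion's decomposition [16]. The four polynomials of §7 correspond to the functions $Q_{a|i}$ of the Hubbard $Q$-system [17].

## 2. Standard tools

If $M=0$, then (2) determines $c$, and (3) says $F\mid x^L-z_\uparrow$. There are $\binom LN=D$ simple solutions, the Bethe vectors are Slater determinants, and all our statements are immediate. **From now on $M\ge1$.** The symbol $\doteq$ means equality up to a nonzero constant depending only on $L,N,M,U,z_\uparrow,z_\downarrow$.

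**Algebraic Bethe ansatz for the inhomogeneous XXX chain** [14, 18]. The vectors $v,v^*$ are symmetric in the $\lambda_l$. Put $P_i=P_{i,i+1}$ and $\check R_i(t)=(1+tP_i)/(1+t)$. The Yang–Baxter equation gives
$$\begin{aligned}v(\dots,u_{i+1},u_i,\dots)&=\check R_i(u_i-u_{i+1})\,v(\mathbf u),\\ v^*(\dots,u_{i+1},u_i,\dots)&=v^*(\mathbf u)\,\check R_i(u_{i+1}-u_i).\end{aligned}\tag{5}$$
Since $\check R_i(t)\check R_i(-t)=1$, the scalar $v^*v$ is symmetric in the $u_j$.

Suppose the $\lambda_l$ are distinct and satisfy $\mathfrak b_l=1$ with no vanishing factor. Then $v$ and $v^*$ are right and left eigenvectors of $\mathsf t(\lambda)=z_\uparrow^{-1}T_{\uparrow\uparrow}+z_\downarrow^{-1}T_{\downarrow\downarrow}$, with eigenvalue
$$\frac{z_\uparrow^{-1}W^+(\lambda)\,a(\lambda-1)+z_\downarrow^{-1}W^-(\lambda)\,a(\lambda+1)}{a(\lambda)}.$$
If $\sigma=1$, then $S^+v=0$. The Gaudin–Korepin formula reads
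$$v^*v=\prod_lW^+(\lambda_l)W^-(\lambda_l)\prod_{l\ne m}\frac{\lambda_l-\lambda_m+1}{\lambda_l-\lambda_m}\,\det\mathsf G,\qquad \mathsf G_{lm}=\frac{\partial\log\mathfrak b_l}{\partial\lambda_m}.\tag{6}$$

**Weighted Bézout theorem.** Let $g_1,\dots,g_n$ be polynomials of weighted degrees at most $d_1,\dots,d_n>0$ in $n$ variables of positive weights $w_i$. Suppose their parts of degree $d_i$ vanish simultaneously only at the origin. Then $g:\mathbb C^n\to\mathbb C^n$ is finite and flat, and every fibre has length $\prod d_i/\prod w_i$.

**Residues** [19, §§5.1–5.2]. Consider $n$ holomorphic equations in $n$ variables with finitely many zeros, and let $\mathcal A$ be the sum of their local algebras. The Grothendieck residue $\operatorname{Res}:\mathcal A\to\mathbb C$ gives a nondegenerate form $\operatorname{Res}(gg')$. A simple zero contributes $g/\mathrm{Jac}$ to $\operatorname{Res}(g)$. Under a holomorphic deformation of the equations and of $g$, the total multiplicity of the nearby zeros is constant, and the sum of their residues is continuous.

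We also need an elementary fact. Put $[p,q]_0=pq$ and $[p,q]_1=pq'-p'q$.

**Lemma 1.** If $[p,q]_0$ is a nonzero monomial, then so are $p$ and $q$. If $[p,q]_1$ is a nonzero monomial and $\deg p<\deg q$, then $p$ is a monomial and $q$ is a monomial plus a scalar multiple of $p$.

*Proof.* The first claim is clear. For the second, let $e_1<e_2$ be the orders of vanishing at $0$ that occur in the span of $p,q$. Then $e_1\le\deg p$ and $e_2\le\deg q$. The Wronskian has order $e_1+e_2-1$ and degree $\deg p+\deg q-1$, so both inequalities are equalities. ∎

## 3. The spin problem

Equation (2) fixes the leading coefficient $\gamma\neq0$ of $c$. Let $\mathcal Y\cong\mathbb C^N$ be the space of pairs $(a,c)$ as in §1.3 with this leading coefficient. The left side of (2) defines a map $(a,c)\mapsto W$ from $\mathcal Y$ to monic polynomials of degree $N$.

Give weight $k$ to the coefficient $k$ places below the leading one. The top-weight part of our map is a multiple of $[a,c]_\sigma$. By Lemma 1 and Bézout's theorem, the map is finite and flat. Let $J\not\equiv0$ be its Jacobian, and let $R=\prod_lc(\lambda_l)$ be the resultant of $a$ and $c$. From (2),
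$$W^+(\lambda_l)=-z_\uparrow a(\lambda_l+1)c(\lambda_l),\qquad W^-(\lambda_l)=z_\downarrow a(\lambda_l-1)c(\lambda_l).\tag{7}$$
So $\mathfrak b_l=1$ wherever $\rho R\ne0$.

**Lemma 2.** Every regular solution of (1) gives a unique point of $\mathcal S$. Moreover, wherever $\rho R\,\Delta(\boldsymbol\lambda)\ne0$ on $\mathcal Y$,
$$J\doteq\frac{\rho R\det\mathsf G}{\Delta(\boldsymbol\lambda)^2},\qquad v^*v\doteq\rho^2RJ.\tag{8}$$

*Proof.* First treat $\boldsymbol\lambda$, $W$ and $c$ as independent, with $\rho\Delta(\boldsymbol\lambda)\neq0$. Expand in partial fractions:
$$\frac W{a^+a^-}=\Pi+\sum_l\Big(\frac{\alpha_l}{u-\lambda_l+\frac12}+\frac{\beta_l}{u-\lambda_l-\frac12}\Big),\qquad \frac ca=\pi+\sum_l\frac{\gamma_l}{u-\lambda_l}.$$
Then $\mathfrak b_l=-z_\uparrow\alpha_l/(z_\downarrow\beta_l)$, and (2) is equivalent to
$$\Pi=z_\downarrow\pi^+-z_\uparrow\pi^-,\qquad\alpha_l=z_\downarrow\gamma_l,\qquad\beta_l=-z_\uparrow\gamma_l.$$
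The first equation determines $\pi$, up to a constant if $\sigma=1$. That constant is fixed by the normalization of $c$. Hence $\mathfrak b=1$ yields a unique $c$. For a regular solution, the first congruence in (3) is $\mathfrak a=1$. The second follows from it and (2), since $a^-(u_j)\ne0$.

Now compare volume forms. Write $dW$ for the product of the differentials of the free coefficients of $W$, and similarly for the other polynomials. The constant term of $\pi$ is omitted if $\sigma=1$. Vandermonde determinants give
$$da\,dc\doteq\Delta(\boldsymbol\lambda)^2\,d\boldsymbol\lambda\,d\pi\,d\boldsymbol\gamma,\qquad d\boldsymbol\lambda\,dW\doteq\rho\,\Delta(\boldsymbol\lambda)^2\,d\boldsymbol\lambda\,d\Pi\,d\boldsymbol\alpha\,d\boldsymbol\beta.$$
On the space of pairs $(\boldsymbol\lambda,W)$ we therefore have
$$dW\,d\log\mathfrak b\doteq\det\mathsf G\;d\boldsymbol\lambda\,dW\doteq\det\mathsf G\;\rho\,\Delta(\boldsymbol\lambda)^2\prod_l\beta_l\;d\boldsymbol\lambda\,d\Pi\,d\boldsymbol\alpha\,d\log\mathfrak b.$$
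Cancel $d\log\mathfrak b$ and restrict to $\mathfrak b=1$. This gives $J\doteq\rho\det\mathsf G\prod_l\gamma_l$. Since $\prod_l\gamma_l=\pm R/\Delta(\boldsymbol\lambda)^2$, the first formula follows. The second follows from it, (6) and (7). ∎

**Lemma 3.** On a dense subset of $\{\rho=0\}\subset\mathcal Y$, the polynomial $W$ has simple roots. Subject to (2), the vectors $\hat v=v/\rho$ and $\hat v^*=v^*/\rho$ are polynomials in $\mathbf u$ and the coordinates of $\mathcal Y$.

*Proof.* The polynomial $\rho$ is squarefree, and $a$ has simple roots on a dense subset of $\{\rho=0\}$. Fix such an $a$. As $c$ varies, the polynomials $W$ form a linear system. Its base points are the common roots of $a^+$ and $a^-$, and they are simple. Bertini's theorem gives the first claim.

Suppose $\lambda_1=\lambda_2+1$. By (2), $\lambda_2+\frac12$ is a root $u_j$ of $W$. The product $T_0(\lambda+1)T_{0'}(\lambda)$, with two auxiliary spaces, is a product of factors $(t+1+P_{0k})(t+P_{0'k})$, where $t=\lambda-u_k-\frac12$. By the Yang–Baxter equation, each factor preserves the covectors symmetric in $0,0'$. For $\lambda=\lambda_2$, the $j$th factor is
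$$P_{0j}(P_{0'j}-1)=(P_{00'}-1)P_{0j},$$
which kills these covectors. Hence $B(\lambda_1)B(\lambda_2)=C(\lambda_1)C(\lambda_2)=0$ for every ordering of $\mathbf u$.

Expand $v$ and $v^*$ in a basis of $\mathbb C[\mathbf u]$ over the symmetric polynomials. By (2), the coefficients are polynomials on $\mathcal Y$. They vanish wherever $\rho=0$ and $W$ has simple roots, so they are divisible by $\rho$. ∎

Let $\mathcal F$ be the space of polynomials $F$, and let $\mathcal X\subset\mathcal Y\times\mathcal F$ be defined by (2). The map $F\mapsto W$ is also finite and flat. So $\mathcal X$ is a complete intersection of dimension $N$, finite and flat over both factors, and each of its components dominates both. It is generically étale over $\mathcal F$, hence reduced. Identities between regular functions on $\mathcal X$ can therefore be checked on a dense subset.

By Lemma 3, the function (4) is regular on $\mathcal X$, since an antisymmetric Laurent polynomial is divisible by $\Delta(\mathbf x)$. The same holds for the dual function
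$$\Phi^*(n)=\frac1{\Delta(\mathbf x^{-1})}\sum_w\operatorname{sgn}(w)\,x_{w1}^{-n_1}\cdots x_{wN}^{-n_N}\,\hat v^*(\mathbf u_w).$$

Consider the following conditions on a point of $\mathcal X$.

- **(G1)** $\rho RJ\,\Delta(\boldsymbol\lambda)\ne0$.
- **(G2)** $u_j-u_k\notin\{0,\pm1\}$ for $j\ne k$, all $x_j^2\ne-1$, and the $2^N$ products $x_K=\prod_{j\in K}x_j$ are distinct.

They hold on a dense open set. There both $\mathbf x$ and $\mathbf u$ are local coordinates, and we define
$$y_j=z_\uparrow\frac{a^+(u_j)}{a^-(u_j)},\qquad\Gamma_{jk}=\frac{\partial\log y_j}{\partial\log x_k}.$$
Call the point *good* if it also satisfies:

- **(G3)** For each proper nonempty $K\subset\{1,\dots,N\}$, there are $j\in K$ and $k\notin K$ with $\Gamma_{jk}\Gamma_{kj}\ne0$.

**Lemma 4.** The good points form a dense Zariski open subset of $\mathcal X$.

*Proof.* Let $G_{jk}=\partial\log y_j/\partial u_k$ and $g_{jl}=((\lambda_l-u_j)^2-\frac14)^{-1}$. Differentiating $\mathfrak b=1$ shows that $G$ is a diagonal matrix plus $g\,\mathsf G^{-1}g^{T}$. So $G$ is symmetric. By translation invariance, its rows sum to zero.

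Suppose (G3) fails on a whole component. Then there is a $K$ such that $G_{jk}=G_{kj}=0$ identically on that component for $j\in K$, $k\notin K$. Start from a point satisfying (G1) and (G2), and replace $u_j$ by $u_j+t$ for $j\in K$. All the $y_j$ stay constant for small $t$.

This path lies on an irreducible curve in $\mathbb C\times\mathcal Y$ that is finite over the $t$-line, and hence surjects onto it. The identities
$$y_ja^-=z_\uparrow a^+,\qquad y_jc^-=z_\downarrow c^+\qquad\text{at the $j$th root of }W$$
hold on the whole curve, with constant $y_j$.

Fix $j\in K$ and $k\notin K$, and take $t=u_k-u_j$. If $y_j\ne y_k$, the identities force $a^+(u_k)=c^+(u_k)=0$. Then $u_k+1$ is a root of $W$ at this value of $t$, which (G2) at the starting point excludes. So all the $y_j$ equal one number $y$. At the starting point, $ya^--z_\uparrow a^+$ then has $N>M$ distinct roots and vanishes. This forces $a^+=a^-$, contradicting $M\ge1$. ∎

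Let $Z=\operatorname{diag}(z_\uparrow,z_\downarrow)$ and define $\Omega(w_1\otimes\dots\otimes w_N)=w_2\otimes\dots\otimes w_N\otimes Zw_1$. Evaluating the transfer matrix at $u_1+\frac12$ gives
$$\check R_{N-1}(u_1-u_N)\cdots\check R_1(u_1-u_2)=\Omega\,\mathsf t(u_1+\tfrac12)/W(u_1+1).$$
By (5) and the eigenvalue formula, at good points and for every ordering of the roots,
$$y_1\,\hat v(u_2,\dots,u_N,u_1)=\Omega\,\hat v(\mathbf u),\qquad y_1^{-1}\,\hat v^*(u_2,\dots,u_N,u_1)=\hat v^*(\mathbf u)\,\Omega^{-1}.\tag{9}$$

Let $\mathcal Y^\circ$ and $\mathcal X^\circ$ be the open sets where $R\ne0$. We claim that $\mathcal S\subset\mathcal X^\circ$. If $\lambda$ is a common root of $a$ and $c$, then $\lambda+\frac12=u_j$ for some $j$ by (2). By (3), $\lambda+1$ is then a common root too. Iterating gives infinitely many roots, which is impossible.

Choose $g_1,g_2\in\mathcal O(\mathcal Y^\circ)[u]$ with $g_1a^-+g_2c^-=1$, and put $Y=z_\uparrow g_1a^++z_\downarrow g_2c^+$. Then
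$$Ya^-\equiv z_\uparrow a^+,\qquad Yc^-\equiv z_\downarrow c^+\pmod W.\tag{10}$$
In particular $Y(u_j)=y_j$ at good points. Since $F$ divides $W(u(x))$, the system (3) is equivalent on $\mathcal X^\circ$ to
$$x^L-Y(u(x))\equiv0\pmod F.$$
The ideal $\mathcal I$ of $\mathcal S$ in $\mathcal O(\mathcal X^\circ)$ is thus generated by the coefficients $r_0,\dots,r_{N-1}$ of this remainder.

## 4. The Bethe vectors lie in $\mathcal H^\circ$

For regular solutions this is classical [1, 2, 12]. We need it modulo the ideal $\mathcal I$.

**Proposition 5.** Modulo $\mathcal I$, we have $H\Psi=E\Psi$, $S^+\Psi=0$ if $\sigma=1$, and $\eta\Psi=0$ if $\tau=1$.

*Proof.* **The infinite line.** The function $\Phi$ satisfies the free lattice equation with energy $E$. Pair the terms of (4) that differ by an adjacent transposition, and use (5). For $n_i=n_{i+1}$ this gives $(1+P_i)\Phi(n)=0$ and
$$\Phi(n+e_i)+\Phi(n-e_{i+1})+P_i\Phi(n+e_{i+1})+P_i\Phi(n-e_i)+U\Phi(n)=0.\tag{11}$$

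By the first relation, the restriction of $\Phi$ to $n_1\le\dots\le n_N$ extends to an antisymmetric function on $\mathbb Z^N$. By (11), this extension solves the Hubbard equation wherever each site is at most doubly occupied. Elsewhere the equation holds by antisymmetry, since $\Lambda^3V=0$. This step uses only (5). It applies equally to $\Phi^*$, because $u(1/x)=-u(x)$.

**Periodicity.** By (9), the difference $\Phi(n_2,\dots,n_N,n_1+L)-(-1)^{N-1}\Omega\Phi(n)$ is $\pm\Delta(\mathbf x)^{-1}$ times the antisymmetrization of
$$\big(x_1^L-Y(u_1)\big)\,x_1^{n_1}\cdots x_N^{n_N}\,\hat v(u_2,\dots,u_N,u_1).$$
Since $x_1^L-Y(u_1)=\sum_kr_kx_1^k$, we obtain, for all $n\in\mathbb Z^N$,
$$\Phi(n_2,\dots,n_N,n_1+L)\equiv(-1)^{N-1}\Omega\,\Phi(n)\pmod{\mathcal I}.\tag{12}$$
So the values with one coordinate equal to $-1$ or $L$ are those required by the twisted boundary condition. Hence $H\Psi\equiv E\Psi$.

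**Spin.** If $\sigma=1$, then $S^+\hat v=0$ at good points, so $S^+\Psi=0$ on $\mathcal X$.

**The operator $\eta$.** Let $\chi_i$ denote contraction with $\langle{\downarrow\uparrow}|-\langle{\uparrow\downarrow}|$ in positions $i,i+1$. Fix $0\le m_1\le\dots\le m_{N-2}<L$. For $n\in\mathbb Z$ put
$$\delta_i(n)=\chi_i\big[\Phi(m_{<i},n,n+1,m_{\ge i})-\Phi(m_{<i},n+1,n,m_{\ge i})\big].$$
Applying $\chi_i$ to (11) gives
$$U\chi_i\Phi(m_{<i},n,n,m_{\ge i})=\delta_i(n)+\delta_i(n-1).$$

We claim that $\delta_i(n)=\delta_{i+1}(n)$ when $m_i=n$. Only three adjacent positions are involved. So it suffices to show that
$$\operatorname{Alt}\big[(x_2-x_1)\chi_1A-(x_3-x_2)\chi_2A\big]=0\tag{13}$$
for generic $u_1,u_2,u_3$ and every family $A\in V^{\otimes3}$ satisfying (5). Here $\operatorname{Alt}$ is antisymmetrization over the orderings.

With zero or three down spins, (13) is trivial. The case of two down spins follows from that of one by spin reversal. With one down spin, the families are spanned by $B(\lambda)|{\uparrow\uparrow\uparrow}\rangle$ as $\lambda$ varies. Its components are $(q_2q_3,\ p_1q_3,\ p_1p_2)$, where $p_j=\lambda-u_j-\frac12$ and $q_j=p_j+1$. Thus
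$$\chi_1A=(1+u_1-u_2)q_3,\qquad\chi_2A=(1+u_2-u_3)p_1.$$
Terms symmetric under a transposition drop out of (13). What remains is
$$\operatorname{Alt}[(x_2-x_1)q_3-(x_3-x_2)p_1]=\operatorname{Alt}[(x_2-x_1)(q_3-p_3)]=\operatorname{Alt}[x_2-x_1]=0.$$
This proves the claim.

Let $i(n)=1+\#\{k:m_k\le n\}$. For $0\le n<L$ we now have
$$U\chi_1\Psi(n,n,m)=\delta_{i(n)}(n)+\delta_{i(n-1)}(n-1).$$
The alternating sum over $n$ telescopes, so $(\eta\Psi)(m)\doteq\delta_1(-1)-(-1)^L\delta_{N-1}(L-1)$. Two applications of (12) give $\delta_{N-1}(L-1)\equiv z_\uparrow z_\downarrow\delta_1(-1)$. Hence $\eta\Psi\equiv0$ when $\tau=1$. ∎

## 5. Scalar products

Let $\Psi^*(s)$ be the covector defined by $\Phi^*$. For an ordered tuple $n$, let $\omega(n)$ be the inverse of the order of its stabilizer. We use the pairing
$$\langle\Psi^*(s'),\Psi(s)\rangle=\sum_{0\le n_1\le\dots\le n_N<L}\omega(n)\,\Phi^*_{s'}(n)\,\Phi_s(n),$$
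which is $1/N!$ times the sum over all configurations.

### 5.1 Sums over ordered configurations

For an interval $\Sigma\subset\mathbb Z$ put
$$I_\Sigma(t_1,\dots,t_k)=\sum_{n_1\le\dots\le n_k\text{ in }\Sigma}\omega(n)\,t_1^{n_1}\cdots t_k^{n_k}.$$
Let $I_+$ and $I_-$ be the rational functions obtained for $\Sigma=[0,\infty)$ and $\Sigma=(-\infty,-1]$. Define a product by
$$(I*I')(t_1,\dots,t_k)=\sum_{j=0}^kI(t_1,\dots,t_j)\,I'(t_{j+1},\dots,t_k),$$
and let $\vartheta$ be the automorphism that multiplies by $t_1\cdots t_k$.

Splitting an interval corresponds to this product. In particular,
$$I_+=I_{\{0\}}*\vartheta I_+,\qquad\vartheta I_-=I_-*I_{\{0\}},\qquad I_{\{0\}}(t_1,\dots,t_k)=1/k!.$$
These recursions show that $I_-*I_+$ is $\vartheta$-invariant, so it vanishes for $k>0$. Since also $I_+=I_{[0,L-1]}*\vartheta^LI_+$, we get
$$I_-*I_+=1,\qquad I_{[0,L-1]}=I_+*\vartheta^LI_-.\tag{14}$$

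The recursions also show that $I_+$ has only simple poles, located on $t_j\cdots t_k=1$. Likewise $I_-$ has only simple poles, located on $t_1\cdots t_j=1$. By the residue on a divisor $t_i\cdots t_j=1$ we mean the restriction after multiplying by $1-t_i\cdots t_j$.

Let $I_0(t_1,\dots,t_p)$ be the residue of $I_+(t_1,\dots,t_p)$ on $t_1\cdots t_p=1$. By (14), the corresponding residue of $I_-$ is $-I_0$. Induction with the two recursions gives
$$\begin{aligned}\operatorname*{res}_{t_{j+1}\cdots t_k=1}I_+&=I_+(t_1,\dots,t_j)\,I_0(t_{j+1},\dots,t_k),\\ \operatorname*{res}_{t_1\cdots t_j=1}I_-&=-I_0(t_1,\dots,t_j)\,I_-(t_{j+1},\dots,t_k).\end{aligned}\tag{15}$$

### 5.2 The kernel

Take independent variables $\mathbf x,\boldsymbol\lambda,\boldsymbol\varphi$ and $\mathbf x',\boldsymbol\lambda',\boldsymbol\varphi'$. With $t_i=x_{wi}/x'_{w'i}$, define
$$\mathcal K=\sum_{w,w'\in S_N}\operatorname{sgn}(ww')\,v^*(\mathbf u'_{w'})\,v(\mathbf u_w)\sum_{k=0}^NI_+(t_1,\dots,t_k)\,I_-(t_{k+1},\dots,t_N)\prod_{i>k}\frac{\varphi_{wi}}{\varphi'_{w'i}}.$$
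Write $\mathcal K_f$ for the specialization $\varphi_j=f(x_j)$, $\varphi'_j=f(x'_j)$, and put
$$S_f(s',s)=\frac{\mathcal K_f}{\rho\rho'\,\Delta(\mathbf x)\,\Delta(\mathbf x'^{-1})}.$$
By (14), $S_f(s',s)=\langle\Psi^*(s'),\Psi(s)\rangle$ when $f=x^L$.

**Lemma 6.** For nonzero $x_i,x'_j,\varphi'_j$, the only poles of $\mathcal K$ are simple poles on $x_i=x'_j$. The residue on $x_i=x'_j$ is divisible by $1-\varphi_i/\varphi'_j$.

*Proof.* The possible poles are simple and lie on the divisors $x_K=x'_{K'}$ with $|K|=|K'|=p$. A term has this pole only if $K$ and $K'$ occupy the same block of positions $j+1,\dots,j+p$, and $k=j$ or $k=j+p$. By (15), these two values of $k$ together contribute
$$I_+(t_1,\dots,t_j)\,I_0(t_{j+1},\dots,t_{j+p})\,I_-(t_{j+p+1},\dots,t_N)\prod_{i>j+p}\frac{\varphi_{wi}}{\varphi'_{w'i}}\cdot\Big(1-\frac{\varphi_K}{\varphi'_{K'}}\Big).$$
This settles $p=1$.

For $p\ge2$, we show that the sum over the orderings of the block vanishes. Expand the other tensor factors in a basis. It then suffices to prove the following: for $p$-particle families $A,A^*$ satisfying (5), the function
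$$Q=\sum_{w,w'\in S_p}\operatorname{sgn}(ww')\,A^*_{w'}A_w\,I_+(t_1,\dots,t_p)$$
has no pole on $\prod x_i=\prod x'_i$.

When all $|x_i|<|x'_j|$, the function $Q$ is the pairing over the half-line of two eigenfunctions of the infinite Hubbard chain. Summation by parts leaves only boundary terms, in which one particle is at $0$ or $-1$:
$$\big(E(\mathbf x)-E(\mathbf x')\big)\,Q=\sum_{w,w'}\operatorname{sgn}(ww')\,A^*_{w'}A_w\,\big(x'_{w'1}-x_{w1}^{-1}\big)\,I_+(t_2,\dots,t_p).$$
The right side has no pole on $\prod x_i=\prod x_i'$. For $p\ge2$, the factor $E(\mathbf x)-E(\mathbf x')$ does not vanish identically on this irreducible divisor. So $Q$ has no pole there. ∎

**Lemma 7 (orthogonality).** Let $s,s'$ be good points with $x_i\ne x'_j$ for all $i,j$. If $\varphi_j=y_j(s)$ and $\varphi'_j=y_j(s')$ for all $j$, then $\mathcal K=0$.

*Proof.* By Lemma 6 and continuity, we may take $\mathbf x,\mathbf x'$ generic. In the term with index $k$, apply (9) $N-k$ times to move the last $N-k$ arguments of $v$ and $v^*$ to the front. This absorbs the factors $\varphi/\varphi'$. The operators $\Omega$ cancel, and so do the signs. After relabelling $w,w'$, the inner sum becomes $(I_-*I_+)(t_1,\dots,t_N)=0$. ∎

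**Lemma 8 (norm).** Let $s$ be good, and let $f$ be a polynomial with $f(x_j)=y_j$ for all $j$. Put $X_j=(d\log f/d\log x)(x_j)$. Then
$$\mathcal K_f(s,s)=v^*v\;\det(\operatorname{diag}X-\Gamma).$$

*Proof.* Fix $s$ and $\varphi_j=y_j$. Let $s'$ vary near $s$, with coordinates $\mathbf x'$. The kernel is affine in each $\epsilon_j=1-\varphi_j/\varphi'_j$. By Lemma 6,
$$\mathcal K=\sum_{K}C_K(\mathbf x')\prod_{j\in K}\frac{\epsilon_j}{1-x_j/x'_j},\tag{16}$$
with each $C_K$ holomorphic at $\mathbf x'=\mathbf x$. Hence $\mathcal K_f(s,s)=\mathcal N(X)$, where
$$\mathcal N(X)=\sum_KC_K(\mathbf x)\prod_{j\in K}X_j.$$
This polynomial depends only on $s$. We determine it in three steps.

*Top coefficient.* Only the terms with $k=0$ contain $\prod_j\epsilon_j$. Let $\mathbf x'\to\mathbf x$ along a generic line. By (G2), $I_-(t_1,\dots,t_N)$ has a pole of order $N$ only when $w=w'$. For these terms $v^*(\mathbf u'_w)v(\mathbf u_w)\to v^*v$, and the sum of $I_-$ over $w=w'$ is $\prod_j(x_j/x'_j-1)^{-1}$. So the coefficient of $X_1\cdots X_N$ in $\mathcal N$ is $v^*v$.

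*Zeros.* Take $\xi\in(\mathbb C^\times)^N$, and put $x'_j=x_je^{\theta\xi_j}$ and $\varphi'_j=y_j(s')$. By Lemma 7, $\mathcal K=0$ for small $\theta\ne0$. Letting $\theta\to0$ in (16) shows that $\mathcal N$ vanishes at $X_j=(\Gamma\xi)_j/\xi_j$. In other words, $\mathcal N(X)=0$ whenever $\operatorname{diag}X-\Gamma$ has a null vector with no zero entry.

*Divisibility.* The polynomial $\mathcal D(X)=\det(\operatorname{diag}X-\Gamma)$ has degree one in each variable. A nontrivial factorization would split the variables into a set $K$ and its complement. For $j\in K$ and $k\notin K$, the coefficient of $\prod_{i\ne j,k}X_i$ would then be a polynomial in $X_j$ times a polynomial in $X_k$. That coefficient is
$$(X_j-\Gamma_{jj})(X_k-\Gamma_{kk})-\Gamma_{jk}\Gamma_{kj},$$
so (G3) shows that $\mathcal D$ is irreducible.

At a generic zero of $\mathcal D$, none of the principal minors $\partial\mathcal D/\partial X_j$ vanishes. The null vector there has no zero entry. Hence $\mathcal D$ divides $\mathcal N$, and comparing top coefficients gives $\mathcal N=v^*v\,\mathcal D$. ∎

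## 6. Perturbing the equations

Let $f=x^L+h$, where $h\in\mathbb C^{2N}$ is a polynomial of degree less than $2N$. Define $\mathcal S_h\subset\mathcal Y^\circ\times\mathcal F$ by $2N$ equations in $2N$ coordinates: the coefficients of (2), and the coefficients of the remainder of $f(x)-Y(u(x))$ modulo $F$. Thus $\mathcal S_0=\mathcal S$. Let $\mathrm{Jac}_h$ be the Jacobian of these equations.

**Lemma 9.** The function $S_f(s',s)$ is regular on the open subset of $\mathcal X^\circ\times\mathcal X^\circ\times\mathbb C^{2N}$ where $\prod_jf(x'_j)\ne0$.

*Proof.* By Lemma 6, $\mathcal K_f$ has no poles there. It is antisymmetric in $\mathbf x$ and in $\mathbf x'$. So $S_f$ is regular where $\rho\rho'\ne0$.

By Lemma 3, $S_f$ is also regular where $\Delta(\mathbf x)\Delta(\mathbf x')\ne0$ and $x_K\ne x'_{K'}$ for all nonempty $K,K'$. The first claim of Lemma 3 shows that this set meets every component of $\{\rho\rho'=0\}$. Thus $S_f$ is regular outside codimension two. A complete intersection is Cohen–Macaulay, so $S_f$ is regular everywhere. ∎

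**Lemma 10.** For generic $h$ the following hold.

1. Every point of $\mathcal S_h$ is good and simple, and satisfies $f(-1/x_j)\ne f(x_j)$ for all $j$.
2. Distinct points of $\mathcal S_h$ have no root $x_j$ in common.

*Proof.* The pairs $(s,h)$ with $s\in\mathcal S_h$ form an affine bundle of rank $N$ over $\mathcal X^\circ$, of pure dimension $2N$. At a good point, $-1/x_j$ is not a root of $F$, so $f(-1/x_j)$ is unconstrained. The pairs where $s$ is not good, or where some $f(-1/x_j)=f(x_j)$, therefore have dimension less than $2N$. Their projection misses a generic $h$. Sard's theorem on the remaining smooth set gives simplicity. This proves (1).

For (2), consider pairs of good points $s,s'$ with exactly $k$ common roots, where $1\le k<N$. They form a manifold of dimension $2N-k$. If both lie in $\mathcal S_h$, then $y_j(s)=y_j(s')$ at the common roots. By (G3), this confines $(s,s')$ to a subset of smaller dimension. For each such pair, the admissible $h$ form a space of dimension $k$. The total dimension is less than $2N$, so a generic $h$ avoids this case.

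If $k=N$, then $a^+a'^--a^-a'^+$ vanishes at $N$ distinct points and has degree less than $2M\le N$. So $a/a'$ is periodic. Hence $a=a'$, and then $s=s'$. ∎

At a good point of $\mathcal S_h$, eliminate $(a,c)$ using (2). Then pass from the coefficients of $F$ to its roots, and from the coefficients of the remainder to its values $f(x_j)-y_j$. This gives
$$\mathrm{Jac}_h\doteq\frac J{\Delta(\mathbf x)^2}\prod_j\frac{f(x_j)}{x_j}\;\det(\operatorname{diag}X-\Gamma).$$
Combining this with Lemma 8 and (8), we obtain
$$S_f(s,s)=\mu_h(s)\,\mathrm{Jac}_h(s),\qquad\mu_h\doteq R\prod_j\frac{x_j^N}{f(x_j)}.\tag{17}$$
The factor $\mu_0$ is regular and nowhere zero on all of $\mathcal X^\circ$, including the points that are not good.

## 7. Counting the solutions

**Proposition 11.** The scheme $\mathcal S$ is finite, and $\dim\mathcal A\ge D=\dim\mathcal H^\circ$.

*Proof.* **Step 1: eliminating $F$.** Define $\bar{\mathcal S}_h\subset\mathcal Y^\circ$ by the $N$ equations
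$$\big(Y-f(x)\big)\big(Y-f(-1/x)\big)\equiv0\pmod W.$$
The left side is invariant under $x\mapsto-1/x$, so it is a polynomial in $u=u(x)$. Factor $Y(u(x))-f(x)$ and use
$$(x-x_j)(-1/x-x_j)=Ux_j\,(u-u_j).$$
This shows that the points of $\bar{\mathcal S}_h$ are exactly the images of the points of $\mathcal S_h$ under the finite map $\mathcal X^\circ\to\mathcal Y^\circ$.

For generic $h$ these points are simple. Indeed, the map is a local isomorphism at good points, and the equations become $(y_j-f(x_j))(y_j-f(-1/x_j))=0$. The second factors are nonzero by Lemma 10.

Suppose $\bar{\mathcal S}_0$ is finite of length at least $D$. Then $\mathcal S$ is finite. For small generic $h$, at least $D$ distinct points of $\bar{\mathcal S}_h$ lie near $\bar{\mathcal S}_0$. By properness, their lifts lie near $\mathcal S$, so $\dim\mathcal A\ge D$. It remains to study $\bar{\mathcal S}_0$.

**Step 2: a matrix in $SL_2(\mathbb C[u])$.** Put $\varepsilon=(-1)^L$, $\kappa=\varepsilon/(z_\uparrow z_\downarrow)$ and $\zeta=z_\downarrow/z_\uparrow$. Thus $\tau=1$ means $\kappa=1$, and $\sigma=1$ means $\zeta=1$. Define the polynomial $\mathsf P$ of degree $L$ by $\mathsf P(u(x))=x^L+(-1/x)^L$. Then $\bar{\mathcal S}_0$ is given by $Y^2-\mathsf PY+\varepsilon\equiv0\pmod W$.

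For polynomials $b,d$ with $ad-bc=1$, set
$$\Theta=z_\uparrow a^+d^--z_\downarrow c^+b^-+\varepsilon\big(z_\uparrow^{-1}a^-d^+-z_\downarrow^{-1}c^-b^+\big).$$
By (10), $Y$ is invertible modulo $W$ and $\Theta\equiv Y+\varepsilon Y^{-1}$. So $\bar{\mathcal S}_0$ is given by $\Theta\equiv\mathsf P\pmod W$.

The pair $(b,d)$ is unique up to adding $g\cdot(a,c)$ with $g$ a polynomial. This changes $\Theta$ by $W\nabla_\kappa g$, where
$$\nabla_\theta g=\theta g^+-g^-.$$
The operator $\nabla_\kappa$ is surjective on polynomials. Its kernel is zero if $\tau=0$, and consists of the constants if $\tau=1$. So each point of $\bar{\mathcal S}_0$ has a unique pair $(b,d)$ with $\Theta=\mathsf P$, provided we require $b$ to have no $u^M$ term when $\tau=1$. The same argument gives uniqueness over any $\mathbb C$-algebra, because $W$ is monic.

To find the degrees, write $(b,d)=(0,1/a)+(b/a)(a,c)$. Then $W\nabla_\kappa(b/a)=\mathsf P+O(1)$ as $u\to\infty$. Hence
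$$\deg b=L-N+M+\tau,\qquad\deg d=L-M+\sigma+\tau.$$
Expanding the products shows that the two conditions on $(b,d)$ are equivalent to
$$ad-bc=1,\qquad\nabla_1a\;\nabla_{\kappa\zeta}d-\nabla_\kappa b\;\nabla_\zeta c=1+\kappa\zeta-\mathsf P/z_\uparrow.\tag{18}$$

**Step 3: Bézout's theorem.** Weight the coefficients of $a,b,c,d$ as in §3, and give $u$ weight one. The left side of the second equation in (18) has weight $L$. Up to a nonzero constant, its top-weight part is as follows, with primes denoting derivatives.

| $(\sigma,\tau)$ | $(0,0)$ | $(1,0)$ | $(0,1)$ | $(1,1)$ |
|---|---|---|---|---|
| top part | $bc$ | $a'd-bc'$ | $a'd-b'c$ | $a'd'-b'c'$ |

The top part of the first equation is $ad=bc$. Its solutions factor as
$$a=p_1q_1,\qquad b=p_1q_2,\qquad c=p_2q_1,\qquad d=p_2q_2.$$
With this substitution, the entry of the table equals $\pm[p_1,p_2]_\sigma\,[q_1,q_2]_\tau$ in all four cases. Also
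$$\deg p_2-\deg p_1=N-2M+\sigma,\qquad\deg q_2-\deg q_1=L-N+\tau.$$

Applied to the leading monomials, this shows that (18) fixes the leading coefficients of $b$ and $d$ to be nonzero constants. Let $\mathcal Q$ be the scheme defined by (18) with these degrees, leading coefficients and normalizations. It has $2L+\sigma+\tau$ unknowns. Its equations have weights $1,\dots,L+\sigma+\tau$ and $1,\dots,L$.

At a common zero of the top parts, $[p_1,p_2]_\sigma[q_1,q_2]_\tau$ is a nonzero monomial. By Lemma 1 and the normalizations of $c$ and $b$, all of $a,b,c,d$ are monomials. So the only common zero is the origin.

The weights of the unknowns run from $1$ to the degree of each polynomial. The weight $N-2M+1$ is omitted from $c$ if $\sigma=1$, and $L-N+1$ is omitted from $b$ if $\tau=1$. Bézout's theorem therefore shows that $\mathcal Q$ has length $D$.

By Step 2, the map $\mathcal Q\to\bar{\mathcal S}_0$ is surjective on points and is a monomorphism. A finite monomorphism is a closed immersion. So $\bar{\mathcal S}_0$ is finite of length at least $D$.

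**Step 4: the dimension of $\mathcal H^\circ$.** Put $p=N-M$, $q=M$ and $m(p,q)=\binom Lp\binom Lq$. The representation theory of $\mathfrak{sl}_2\oplus\mathfrak{sl}_2$ gives
$$\dim\mathcal H^\circ=m(p,q)-\sigma\,m(p+1,q-1)-\tau\,m(p-1,q-1)+\sigma\tau\,m(p,q-2).$$
For $(\sigma,\tau)=(1,0)$, $(0,1)$ and $(1,1)$, the ratio of this to $m(p,q)$ is, respectively,
$$\frac{(L+1)(p-q+1)}{(p+1)(L-q+1)},\qquad\frac{(L+1)(L-N+1)}{(L-p+1)(L-q+1)},$$
$$\frac{(L+1)(L+2)(p-q+1)(L-N+1)}{(p+1)(L-p+1)(L-q+1)(L-q+2)}.$$
In every case $\dim\mathcal H^\circ=D$. ∎

## 8. Proofs of the main results

### Proof of Theorem A

By Proposition 11, the residue $\operatorname{Res}:\mathcal A\to\mathbb C$ of the system $\mathcal S_0$ is defined. For $g\in\mathcal A$ put
$$\mathcal B(g)=\operatorname{Res}(g\Psi),\qquad\mathcal B^*(g)=\operatorname{Res}(g\Psi^*).$$
By Proposition 5, $\mathcal B$ maps into $\mathcal H^\circ$ and $H\mathcal B(g)=\mathcal B(Eg)$.

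Lift $g,g'\in\mathcal A$ to regular functions, and take $h$ small and generic. Lemmas 7 and 10 and formula (17) give
$$\sum_{s,s'}\frac{g'(s')\,g(s)\,S_f(s',s)}{\mathrm{Jac}_h(s')\,\mathrm{Jac}_h(s)}=\sum_s\frac{g'(s)\,g(s)\,\mu_h(s)}{\mathrm{Jac}_h(s)},$$
where the sums run over the points of $\mathcal S_h$ near $\mathcal S$.

Now let $h\to0$. By Lemma 9, $S_f-S_{x^L}$ is regular and vanishes at $h=0$. Its contribution to the left side tends to zero, by continuity of residues for the product system. The contribution of $S_{x^L}=\langle\Psi^*,\Psi\rangle$ factorizes. We obtain
$$\langle\mathcal B^*(g'),\mathcal B(g)\rangle=\operatorname{Res}(\mu_0\,g\,g').\tag{19}$$
Since $\mu_0$ is a unit, the right side is nondegenerate. So $\mathcal B$ is injective. By Proposition 11 it is an isomorphism, and $\dim\mathcal A=D$.

For $s\in\mathcal S$, nondegeneracy gives a unique $g_s\in\mathcal A$ with $\operatorname{Res}(g_sg)=g(s)$ for all $g$. The $g_s$ are linearly independent, and $\Psi(s)=\mathcal B(g_s)$. Hence the $\Psi(s)$ are linearly independent. They are eigenvectors by Proposition 5. ∎

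### Proof of Theorem B

The element $g_{s'}$ is annihilated by the maximal ideal of $s'$. By (19),
$$\langle\Psi^*(s'),\Psi(s)\rangle=\mu_0(s)\,g_{s'}(s).\tag{20}$$
If this is nonzero, then $g_{s'}$ is a unit in the local algebra at $s$. That forces $s'=s$, and forces the maximal ideal of that local algebra to vanish. So (20) is zero unless $s'=s$ and $s$ is simple.

Put $x^\sharp=1/\bar x$ and $\lambda^\sharp=-\bar\lambda$. Since $U$ is real, $u(x^\sharp)=-\overline{u(x)}$. Apply the operation $g(u)\mapsto\overline{g(-\bar u)}$ to $a$ and $c$, and rescale them. This operation interchanges the shifts $\pm$, and $\bar z_\alpha=z_\alpha^{-1}$. So (2) and (3) are preserved, and we obtain an involution $s\mapsto s^\sharp$ of $\mathcal X$ that preserves $\mathcal S$.

As a matrix in the auxiliary space, each factor of $T$ is
$$\ell(t)=\begin{pmatrix}t+S^z&S^-\\S^+&t-S^z\end{pmatrix},\qquad t=\lambda-u_j.$$
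Its entrywise adjoint is $-\sigma^y\ell(-\bar t)\sigma^y$, where $\sigma^y$ is the Pauli matrix. Therefore
$$v(\mathbf u,\boldsymbol\lambda)^\dagger=(-1)^{M(N+1)}\,v^*(-\bar{\mathbf u},-\bar{\boldsymbol\lambda}).\tag{21}$$
It follows that $\Psi(s)^\dagger=(-1)^{M(N+1)}\Psi^*(s^\sharp)$ at good points, and by continuity on all of $\mathcal X$.

Let $s\in\mathcal S$. Since $\Psi(s)\ne0$, we have $\langle\Psi^*(s^\sharp),\Psi(s)\rangle\ne0$. By (20), $s^\sharp=s$ and $s$ is simple. So $\mathcal S$ has $D$ distinct points. Their Bethe vectors are orthogonal by (20), and they form a basis by Theorem A. ∎

### Proof of Theorem C

Let $s$ be a regular solution. Approximate it by good points of $\mathcal X$. Since the $x_j$ are distinct, Lagrange interpolation gives polynomials $h\to0$ such that the approximating points lie in $\mathcal S_h$.

At these points use Lemma 8 and (6). By the Schur complement formula, $\det\mathsf G\cdot\det(\operatorname{diag}X-\Gamma)$ is the Jacobian of $(\log\mathfrak a,\log\mathfrak b)$, with $f$ in place of $x^L$. Passing to the limit gives
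$$\mathcal K_{x^L}(s,s)=\prod_lW^+(\lambda_l)W^-(\lambda_l)\prod_{l<m}\Big(1-\frac1{(\lambda_l-\lambda_m)^2}\Big)\det\frac{\partial(\log\mathfrak a,\log\mathfrak b)}{\partial(\log\mathbf x,\boldsymbol\lambda)}.$$

By Theorem B, $s^\sharp=s$, and $\mathbf x^\sharp$ differs from $\mathbf x$ by $M'$ transpositions. Also $\overline{\prod_lW^+(\lambda_l)}=(-1)^{MN}\prod_lW^-(\lambda_l)$. With (21), this gives
$$\sum_n|\psi(n)|^2=(-1)^{M+M'}N!\;\frac{\mathcal K_{x^L}(s,s)}{\prod_lW^+(\lambda_l)W^-(\lambda_l)},$$
which is the stated formula. ∎

### Proof of Corollary D

Put $z_\alpha=t^{-L}\zeta_\alpha$ with $\zeta_\uparrow\ne\zeta_\downarrow$. Substitute $x_j=\xi_j/t$, and $\lambda_l=u_l+\nu_l$ for $l\le M$. For distinct $\xi_j$, the equations (1) extend holomorphically to $t=0$. There they are equivalent to
$$\xi_j^L=\zeta_\downarrow\ \ (j\le M),\qquad\xi_j^L=\zeta_\uparrow\ \ (j>M),\qquad\frac{\nu_l-\frac12}{\nu_l+\frac12}=\frac{\zeta_\downarrow}{\zeta_\uparrow}.$$
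Up to ordering, this system has $\binom LM\binom L{N-M}$ solutions, all nondegenerate. By the implicit function theorem, they give that many regular solutions of (1) for an open set of twists.

The set of twists with at least that many regular solutions is constructible. It therefore contains a nonempty Zariski open set. By Theorem A the corresponding Bethe vectors are linearly independent, and their number is $\dim\mathcal H_{N,M}$. ∎
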